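\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}

\begin{center}
\textbf{\large Volume-Preserving Changes of Variable\\ and Eigenfunction Expansions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
{\small \textsc{Abstract.} We prove that on every closed Riemannian manifold of dimension $d\geq2$ each continuous function acquires a uniformly convergent Laplace eigenfunction expansion after a suitable volume-preserving homeomorphism. One homeomorphism serves a whole compact family of functions. For a single function, it and its inverse can be made H\"older of any order less than $1$. This solves the multidimensional version of Luzin's problem on absolutely continuous changes of variable for eigenfunction expansions, including spherical sums on tori and series of spherical harmonics.}
\end{quotation}

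\begin{center}
\textbf{1. Introduction}
\end{center}

Can a change of variable always make the eigenfunction expansion of a continuous function converge uniformly, and must it distort the volume to do so? On the circle these questions are classical. P\'al and Bohr proved that every real $f\in C(\mathbb T)$ has a uniformly convergent Fourier series after composition with a suitable homeomorphism (see [1, Ch.~4, Sec.~12]). Kahane and Katznelson [5] found that one homeomorphism can serve any given compact subset of $C(\mathbb T)$.

These homeomorphisms are in general singular, and Luzin asked whether an absolutely continuous one can be used. For a single function, Kozma and Olevskii [6] proved that it can. The history of the problem is told in [7].

Much less is known in several variables. Sahakian extended the Bohr--P\'al theorem to rectangular sums on $\mathbb T^d$ [14], and the Kahane--Katznelson theorem to circular and triangular sums on $\mathbb T^2$ [15]. We know of no published solution of Luzin's problem in any dimension $d\geq2$. Nor do we know of a published Bohr--P\'al theorem on a curved manifold, even on the sphere $S^2$. The obstacle is larger than on the circle, since the Lebesgue constants of spherical sums grow like $\lambda^{(d-1)/2}$ rather than $\log\lambda$. Even the simplest step functions cause trouble: for $d\geq3$ the spherical sums of the indicator of a ball diverge at its center [13].

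Here we solve Luzin's problem on every closed Riemannian manifold of dimension $d\geq2$. The homeomorphism that we construct preserves the volume, and it serves a whole compact family. On the circle, compact families cannot be treated even by absolutely continuous homeomorphisms (see Section~5).

The proof follows the scheme by which Lebedev and Olevskii [9] turn continuous functions into Fourier multipliers. One fixes classes of functions of rank $\nu$ which obey the required estimate with some constants $c(\nu)$. Only then does one choose the change of variable, so that the superposition becomes a telescoping series whose $\nu$th term has rank $\nu$ and is much smaller than $1/c(\nu)$. Earlier forms of this device appear in [5] and [8], and we take from [8] the use of a series of Cantor functions.

Two things have to be added. The change of variable in [9] collapses volume. We enlarge the classes so that the volume can be restored by the Oxtoby--Ulam theorem. Also, on a manifold there is no Littlewood--Paley theorem or explicit kernel to supply the constants $c(\nu)$. We obtain them by first moving all the classes by one volume-preserving homeomorphism. It is produced from a random homeomorphism by removing the randomness one scale at a time, a strategy due, on the circle, to Kozma and Olevskii [6].

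We state the results in Section 2, collect known facts in Section 3, and give the proofs in Section 4. Section 5 discusses sharpness and some remaining questions.

\begin{center}
\textbf{2. Statement of Results}
\end{center}

Throughout, $M$ is a smooth compact connected Riemannian manifold without boundary, of dimension $d\geq2$, and $\Delta\geq0$ is its Laplacian. Fix any orthonormal basis of eigenfunctions, $\Delta e_i=\lambda_i^2e_i$, with $0=\lambda_0\leq\lambda_1\leq\ldots$, and put
$$
S_nf=\sum_{i\leq n}\langle f,e_i\rangle e_i .
$$
On $\mathbb T^d$ these sums include the spherical partial sums of the Fourier series. On $S^d$ they include the partial sums of the series of spherical harmonics. Functions may be complex-valued.

\medskip
\textsc{Theorem 1.} \emph{For every compact set $K\subset C(M)$ there is a volume-preserving homeomorphism $h$ of $M$ such that}
$$
\sup_{f\in K}\|S_n(f\circ h)-f\circ h\|_\infty\to0,\qquad n\to\infty .
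$$

\textsc{Theorem 2.} \emph{Let $f\in L^\infty(M)$ and $0<\alpha<1$. There is a volume-preserving homeomorphism $h$ of $M$, with $h$ and $h^{-1}$ H\"older of order $\alpha$, such that the sums $S_n(f\circ h)$ are uniformly bounded and converge to $f\circ h$ at each of its Lebesgue points. If $f$ is continuous, they converge uniformly.}

\begin{center}
\textbf{3. Preliminaries}
\end{center}

We rescale the metric so that $\mathrm{diam}\,M\leq1$. The closed ball with center $x$ and radius $r$ is $B(x,r)$. The letter $C$ denotes constants that depend only on $M$ and, in the Proposition below, on $\alpha$.

\medskip
A. For $x\in M$ and $s\geq0$ we have ([4], [16])
$$
\sum_{s\leq\lambda_i\leq s+1}|e_i(x)|^2\leq C(1+s)^{d-1},\qquad
\sum_{\lambda_i\leq s}|\nabla e_i(x)|^2\leq C(1+s)^{d+2}.
\eqno(1)
$$

B. If $m$ is an even Schwartz function and $\widehat m$ is supported in $[-r,r]$, then the kernel of $m(\sqrt\Delta)$ vanishes for $\mathrm{dist}(x,y)>r$ (finite propagation speed, see [2]).

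\medskip
C. Put $N=2d^2$ and let $\|u\|_*=\sum_{s=0}^{2N}\|\nabla^su\|_\infty$ be the norm in $W^{2N,\infty}(M)$. Its closed balls are closed under uniform convergence, and
$$
\|\nabla^su\|_\infty\leq C\|u\|_\infty^{1-s/(2N)}\|u\|_*^{s/(2N)},\qquad 0\leq s\leq2N .
\eqno(2)
$$

D. Fix a smooth triangulation of $M$ (see [11]). In a $d$-simplex, the set where the barycentric coordinate $t_v$ is the largest is parametrized by $y=(t_w/t_v)_{w\neq v}\in[0,1]^d$. This cuts $M$ into finitely many smoothly embedded \emph{cubes}. In each of them the distance is comparable to the Euclidean one, and the volume has a smooth positive density.

Let $\varphi$ be a continuous nondecreasing map of $[0,1]$ onto itself. The maps $y\mapsto(\varphi(y_1),\ldots,\varphi(y_d))$ of the cubes agree on overlaps. Indeed, each of them replaces every $t_w$ by $\varphi(t_w/\max t)$ and normalizes.

For $r=1,\frac12,\frac14,\ldots$, let $\mathcal D_r$ be the family of all dyadic subcubes of side $r$ of our cubes. We call them \emph{cells}.

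\medskip
E. A finite Borel measure on a closed box in $\mathbb R^d$ is \emph{good} if it has no atoms, is positive on nonempty open sets, and vanishes on the boundary. By the Oxtoby--Ulam theorem [12, Theorem~2], any two good measures of the same total mass are carried one to the other by a homeomorphism of the box that fixes the boundary pointwise.

\begin{center}
\textbf{4. Proofs of the Theorems}
\end{center}

We begin with four lemmas. The first is a variant of the hierarchical choice of signs in [6], where the idea is traced to Kashin. The halving at the end of its proof is the rounding device of [10].

\medskip
\textsc{Lemma 1.} \emph{Let $\mathcal X$ be a finite set, let $\mathcal E_1,\mathcal E_2,\ldots$ be partitions of $\mathcal X$, each refining the next, and let $\Pi_Q$, $Q\in\mathcal X$, be random elements. Consider finitely many sums
$$
Y=\sum_{Q\in B}\eta_Q(\Pi_Q),\qquad \mathbb E\,\eta_Q(\Pi_Q)=0,\qquad \sum_{Q\in B}\sup|\eta_Q|^2\leq1,
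$$
each with its own real functions $\eta_Q$ and each attached to a pair $(i,B)$, $B\in\mathcal E_i$. Suppose that at most $\exp(A2^i)$ sums are attached to any one pair, where $A>0$. Then values of the $\Pi_Q$ can be chosen so that every sum satisfies $|Y|\leq5\sqrt{A+1}\,2^i$.}

\medskip
\emph{Proof.} First consider sums $Y=\sum v_Q\epsilon_Q$ with signs $\epsilon_Q$ and $\sum v_Q^2\leq1$. We construct laws $\pi_i$ on $\{\pm1\}^{\mathcal X}$, starting from the uniform law $\pi_0$. The law $\pi_i$ will be a product of symmetric laws over the blocks of $\mathcal E_i$ and will satisfy
$$
\mathbb E_{\pi_i}\exp\sum v_Q\epsilon_Q\leq\exp\big(2^{i-1}|v|^2\big)\qquad\text{for all real }v .
$$
Under $\pi_{i-1}$, a given sum exceeds $\sqrt{A+1}\,2^i$ in modulus with probability at most $2\exp(-(A+1)2^i)$. So, with probability at least $1/2$, none of the sums attached to $(i,B)$ does. Condition each block $B\in\mathcal E_i$ on this symmetric event, and call the result $\pi_i$. If $v$ is supported in $B$, $Y=\sum v_Q\epsilon_Q$ and $x=2^{i-2}|v|^2$, then
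$$
\mathbb E_{\pi_i}e^Y=1+\mathbb E_{\pi_i}(\cosh Y-1)\leq1+2(e^x-1)\leq e^{2x}.
$$
Multiplying over the blocks completes the induction. The supports of the $\pi_i$ decrease, so some choice of signs gives $|Y|\leq\sqrt{A+1}\,2^i$ for all the sums.

In the general case take $n$ independent samples of each $\Pi_Q$, where $n$ is a power of $2$, and replace each $\eta_Q(\Pi_Q)$ by its sample mean. By the law of large numbers we can fix $n$ and the samples so that all the resulting sums are at most $1$ in modulus. Now pair off the samples of each $\Pi_Q$ and keep one from every pair. A sum changes by
$$
\sum_{\text{pairs}}\pm\frac{\eta_Q(\Pi)-\eta_Q(\Pi')}{n},
$$
and this coefficient vector has length at most $\sqrt{2/n}$. By the case of signs, applied to the set of pairs with the inherited partitions, all the changes can be made at most $\sqrt{2/n}\sqrt{A+1}\,2^i$. Repeat until one sample of each $\Pi_Q$ is left. The factors $\sqrt{2/n}$ add up to less than $4$, and the lemma follows.

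\medskip
The next lemma is a simple continuity property of the Oxtoby--Ulam theorem (compare [3]).

\medskip
\textsc{Lemma 2.} \emph{Let $\mu,\mu_1,\mu_2,\ldots$ be good measures on $[0,1]^d$ of the same total mass, with $\mu_i\to\mu$ weakly, and let $\varepsilon>0$. For all large $i$, the measure $\mu_i$ is carried to $\mu$ by a homeomorphism that fixes the boundary pointwise and moves no point by more than $\varepsilon$.}

\medskip
\emph{Proof.} Cut the cube into a grid of boxes of diameter at most $\varepsilon/5$ by hyperplanes that are null for all our measures. Order the boxes $Q_1,Q_2,\ldots$ so that consecutive ones share a face. Then $\mu_i(Q_j)\to\mu(Q_j)>0$, so the numbers $s_j=\sum_{k\leq j}(\mu_i(Q_k)-\mu(Q_k))$ are small for large $i$.

We transfer the signed mass $s_j$ from $Q_j$ to $Q_{j+1}$, first for all odd $j$ and then for all even $j$. Each transfer is an application of E in the box $Q_j\cup Q_{j+1}$, the new measure being a positive multiple of $\mu$ on each of its two parts. After this every $Q_j$ has mass $\mu(Q_j)$, and we apply E in each $Q_j$. The three rounds move a point by at most $\varepsilon$ in all.

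\medskip
We next split $S_n$ according to the distance at which it acts. Fix an even Schwartz function $\rho$ with $\int\rho=1$ and $\widehat\rho$ supported in $[-1,1]$, and put
$$
m_{\lambda,r}(s)=\int_{r(s-\lambda)}^{r(s+\lambda)}\rho(t)\,dt .
$$
This function is even, and its Fourier transform is supported in $[-r,r]$. Let $\lambda=\lambda_n\geq2$ and $2^l\leq\lambda<2^{l+1}$. Define
$$
W_{n,j}=m_{\lambda,2^{j-l}}(\sqrt\Delta)\quad(0\leq j<l),\qquad W_{n,l}=S_n,
$$
$$
D_{n,j}=W_{n,j}-W_{n,j-1}\quad(1\leq j\leq l).
$$
Given $n$, $j$ and $x\in M$, we write $R=2^j$ and $r=2^{j-l}$. We define $F$ by $D_{n,j}u(x)=\int Fu$, and set $\widetilde F=2^{-ld/2}R^{1/2}F$. For $Z\in\mathcal D_r$ and $T\geq2$, let $\mathcal F(Z,T)$ be the set of all $\widetilde F$ with this value of $r$, with $x\in Z$, and with $R\leq T^2$.

\medskip
\textsc{Lemma 3.} (i) \emph{$F$ vanishes outside $B(x,r)$, and $\|\widetilde F\|_2\leq C$, $\|\widetilde F\|_{C^1}\leq C2^{l(d+3)/2}$.}

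(ii) \emph{$\mathcal F(Z,T)$ contains a $T^{-d/2}$-net in the $L^2$ metric with at most $CT^C$ elements.}

(iii) \emph{Let $b=R^{1/(4d)}2^{-l}$. If $\|u\|_\infty\leq A$ and $\|u\|_*\leq Ab^{-2N}$, then $|\int Fu|\leq CA/R$.}

(iv) \emph{If $G\in L^\infty(M)$ and $\|D_{n,j}G\|_\infty\leq A2^{-j/4}$ for all $n,j$, then for $0\leq j<l$}
$$
|S_nG(x)-G(x)|\leq C(A+|G(x)|)2^{-j/4}+C2^{ld}\int_{B(x,2^{j-l})}|G(y)-G(x)|\,dy .
\eqno(3)
$$

\emph{Proof.} For $s\geq0$ the function $m_{\lambda,r}(s)$ differs from $1_{[0,\lambda]}(s)$ by $O((1+r|s-\lambda|)^{-p})$ for every $p$. Hence $F=\sum\beta_ie_i(x)\overline{e_i}$, where
$$
|\beta_i|\leq C_p(1+r|\lambda_i-\lambda|)^{-p}\qquad\text{for every }p .
\eqno(4)
$$
Since $1/\lambda\leq r\leq1$, it follows from (1) that any numbers satisfying (4) obey
$$
\sum|\beta_i|^2|e_i(y)|^2\leq C\lambda^{d-1}/r,\qquad
\sum|\beta_i|^2|\nabla e_i(y)|^2\leq C\lambda^{d+2}.
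\eqno(5)
$$

(i) The support is given by B when $j<l$, and $B(x,1)=M$. The $L^2$ bound is (5). Applying (5) to $|\beta_i|^{1/2}$ gives $\|F\|_{C^1}\leq C\lambda^{d+1}$, and $R\leq2^l$.

(ii) There are at most $2\log_2T$ values of $j$, and $j$ determines $l$. By (5), $\widetilde F$ is Lipschitz in $x$, as an element of $L^2$, with constant $CT^3/r$. If $r<1$, then $\widetilde F$ depends on $n$ only through $\lambda$, which lies in an interval of length at most $T^2/r$. The numbers $r^{-1}\partial\beta_i/\partial\lambda$ satisfy (4), so $\widetilde F$ is Lipschitz in $\lambda$ with constant $Cr$. If $r=1$, then $\lambda_n\leq2T^2$, which by (1) leaves at most $CT^{2d}$ values of $n$. In both cases (ii) follows.

(iii) Take a smooth $\chi$ equal to $1$ on $B(x,r)$, with support of volume at most $Cr^d$ and with $|\nabla^s\chi|\leq Cr^{-s}$. Put $u_1=\chi u$. Since $b\leq r$, inequality (2) gives $\|u_1+b^{2N}\Delta^Nu_1\|_2\leq CAr^{d/2}$. The numbers
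$$
R^d\beta_i\big/\big(1+(b\lambda_i)^{2N}\big)
$$
satisfy (4). Indeed, $(b\lambda_i)^{2N}\geq R^d/C$ if $\lambda_i\geq\lambda/2$, and $r|\lambda_i-\lambda|\geq R/2$ otherwise. By the Cauchy--Schwarz inequality and (5),
$$
\Big|\int Fu\Big|=\Big|\sum\beta_i\langle u_1,e_i\rangle e_i(x)\Big|\leq CAr^{d/2}R^{-d}\lambda^{d/2}\leq CA/R .
$$

(iv) We have $\|S_nG-W_{n,j}G\|_\infty\leq CA2^{-j/4}$. The kernel of $W_{n,j}$ at $x$ is supported in $B(x,2^{j-l})$, is bounded by $C2^{ld}$ in view of (1), and has integral $m_{\lambda,2^{j-l}}(0)=1+O(2^{-j})$. This gives (3).

\medskip
The last lemma provides random homeomorphisms that are local and whose averages are smoothing.

\medskip
\textsc{Lemma 4.} \emph{There are constants $L,C_0\geq1$, depending only on $M$, with the following property. For each $\varepsilon>0$ and all sufficiently small $a>0$ there are a finite marked Poisson process on $M$ and a rule assigning a volume-preserving homeomorphism $\psi$ to every finite marked configuration, such that}

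(a) \emph{$\psi$ and $\psi^{-1}$ are $L$-Lipschitz, and $\mathrm{dist}(\psi(y),y)\leq C_0a$;}

(b) \emph{$\psi(y)$ depends only on the marked points in $B(y,C_0a)$, and the empty configuration gives the identity;}

(c) \emph{the operator $Pu(y)=\mathbb E\,u(\psi(y))$ satisfies $\|Pu\|_*\leq(1+C_0a)\|u\|_*$;}

(d) \emph{if $u$ is a Borel function with $|u|\leq1$, then $Pu=u'+u''$, where $\|u'\|_*\leq C_\varepsilon a^{-2N}$ and $|u''|\leq\varepsilon$.}

\medskip
\emph{Proof.} We first describe a stationary model in $\mathbb R^d$, a variant of Matheron's dead leaves model. Let $0<\varepsilon_1<1$. Choose a finite family $\mathcal B$ of disjoint open balls in $[0,1]^d$, of diameters less than $\varepsilon_1$ and total volume greater than $1-\varepsilon_1$. Take a Poisson process of unit intensity in $\mathbb R^d\times[0,1/\varepsilon_1]$. A point $(z,\tau)$ brings, at time $\tau$, the cube $z+[0,1]^d$ and the balls $z+B$, $B\in\mathcal B$. Each ball has two independent marks: a Haar-distributed orthogonal matrix $O$, and a number $\gamma$ uniform in $[0,1]$. A ball is \emph{visible} if it misses the cubes of all other points whose time is not later than its own. Visible balls are pairwise disjoint.

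Let $J$ be the map of the unit ball that rotates $x$ through the angle $1-|x|$ in the plane of the first two coordinates. To \emph{twist} a ball is to apply $OJO^{-1}$, transferred to that ball by translation and dilation. Twisting any set of visible balls gives a measure-preserving homeomorphism which, together with its inverse, is $2$-Lipschitz and moves points by less than $1$.

Let $c$ be the center of the visible ball containing the origin, and let $v$ be the displacement of the origin when this ball is twisted. If there is no such ball, put $c=v=0$. With probability at least
$$
(1-e^{-1/\varepsilon_1})(1-\varepsilon_1)(1+2\varepsilon_1)^{-d}
$$
there is an earliest cube meeting $[-\varepsilon_1,\varepsilon_1]^d$, and one of its balls contains the origin. That ball lies in $[-\varepsilon_1,\varepsilon_1]^d$, so it is visible. Given this event and the radius $\varrho$ of the ball, the position of the origin in the ball is uniform and independent of $O$. Hence the conditional law of $v$ is rotation invariant, and $|v|$ is distributed as
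$$
2\varrho\,(x_1^2+x_2^2)^{1/2}\sin\frac{1-|x|}2,
$$
with $x$ uniform in the unit ball. On almost every ray this is a nonconstant analytic function of $|x|$, so the conditional law of $v$ is absolutely continuous. We can therefore fix $\varepsilon_1$ so that the law of $v$ is within $\varepsilon$, in total variation norm, of a measure with a smooth density supported in $\{|v|\leq2\}$.

Now cover $M$ by finitely many charts in which the volume is Lebesgue measure. (In any chart, replace $y_1$ by a primitive of the volume density with respect to $y_1$.) Choose a smooth partition of unity $\zeta_1,\ldots,\zeta_{i_0}$ and smooth functions $\widetilde\zeta_i,\chi_i$ with values in $[0,1]$ and compact support in the $i$th chart. We require $\widetilde\zeta_i=1$ near $\mathrm{supp}\,\zeta_i$ and $\chi_i=1$ near $\mathrm{supp}\,\widetilde\zeta_i$.

In the $i$th chart take an independent copy of the model, dilated by $a$. Twist those visible balls whose mark $\gamma$ is less than the value of $\chi_i$ at the center. For small $a$ this defines a homeomorphism $\psi^{(i)}$ of $M$. Only the Poisson points located in the chart matter, and we regard them as marked points of $M$. The map $\psi=\psi^{(1)}\circ\cdots\circ\psi^{(i_0)}$ satisfies (a) and (b), with constants independent of $\varepsilon$.

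We have $P=P^{(i_0)}\cdots P^{(1)}$, where, by stationarity,
$$
P^{(i)}u(y)=\mathbb E\big[\chi_i(y+ac)\,u(y+av)+(1-\chi_i(y+ac))\,u(y)\big].
\eqno(6)
$$
The law of $(c,v)$ does not depend on $y$, and $|c|,|v|\leq1$. Fix $c$ and $v$, and apply $\nabla^s$, $s\leq2N$, to the bracket. Translation by $av$ commutes with coordinate derivatives and changes the metric and connection coefficients by $O(a)$. So the terms in which $\chi_i$ is not differentiated are bounded in total by $\|\nabla^su\|_\infty+Ca\|u\|_*$. The other terms contain a derivative of $u(\cdot+av)-u$ of order less than $2N$, and are bounded by $Ca\|u\|_*$. This proves (c).

For (d), put $u_i=P^{(i-1)}\cdots P^{(1)}u$, so that $|u_i|\leq1$. For small $a$,
$$
Pu=\sum_i\zeta_i\,P^{(i_0)}\cdots P^{(i+1)}\big(\widetilde\zeta_i\,P^{(i)}u_i\big).
$$
On $\mathrm{supp}\,\widetilde\zeta_i$, formula (6) reads $P^{(i)}u_i(y)=\mathbb E\,u_i(y+av)$. Replacing the law of $v$ by the smooth density chosen above, we split $\widetilde\zeta_iP^{(i)}u_i$ into a function of $*$-norm at most $C_\varepsilon a^{-2N}$ and a function bounded by $\varepsilon$. The remaining operators are bounded in the $*$-norm and contract the supremum norm. This proves (d).

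\medskip
We can now produce the constants $c(\nu)$. Call a linear subspace $\mathcal V\subset L^\infty(M)$ \emph{thin} if there is a constant $c$ with the following property. Whenever $0<\delta\leq s\leq1$ and $E\subset M$ has diameter at most $s$, there are Borel functions $u_1,\ldots,u_p$ with $|u_i|\leq1$ and
$$
p\leq c\bigg(\frac{\log(2/\delta)}{\log(2/s)}\bigg)^c,
\eqno(7)
$$
such that for every $g\in\mathcal V$ with $\|g\|_\infty\leq1$ there are numbers $b_i$, $|b_i|\leq1$, for which
$$
\Big|\int\Big(g-\sum b_iu_i\Big)v\Big|\leq c\,\delta\,\|v\|_{C^{1/2}(M)}\qquad\text{for all $v$ vanishing outside }E .
\eqno(8)
$$
Every one-dimensional space is thin.

\medskip
\textsc{Proposition.} \emph{Let $\mathcal V_0,\mathcal V_1,\ldots$ be thin spaces and let $1/2\leq\alpha<1$. There are constants $c(\nu)$ and a volume-preserving homeomorphism $H$, with $H$ and $H^{-1}$ H\"older of order $\alpha$, such that for all $\nu,n,j$}
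$$
\|D_{n,j}(g\circ H)\|_\infty\leq c(\nu)\,2^{-j/4}\|g\|_\infty,\qquad g\in\mathcal V_\nu .
\eqno(9)
$$

\emph{Proof. Step 1: infinite compositions.} Let $q\geq2$ be a power of $2$ with $L\leq q^{1-\alpha}$. Put $\varepsilon=q^{-2N}/2$ and $a_k=a_0q^{-k}$, where $a_0\leq1$ is a power of $2$ so small that Lemma 4 applies to all $a\leq a_0$. For $k\geq1$, let $\psi_k$ and $P_k$ be given by Lemma 4 with $a=a_k$, the Poisson processes being independent. Put
$$
H_0=\mathrm{id},\qquad H_k=\psi_1\circ\cdots\circ\psi_k,\qquad\Psi_k=\psi_{k+1}\circ\psi_{k+2}\circ\cdots .
$$
Appending $\psi_i$ changes a partial composition by at most $C_0L^ia_i$, and changes its inverse by at most $C_0a_i$. Thus, for every choice of the configurations, $\Psi_k$ is a volume-preserving homeomorphism that moves points by at most $2C_0a_{k+1}$.

Let $q^{-k-1}<\mathrm{dist}(y,y')\leq q^{-k}$. Writing $\Psi_0=H_k\circ\Psi_k$, we see that the images of $y,y'$ under $\Psi_0$ or $\Psi_0^{-1}$ are at distance at most
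$$
CL^kq^{-k}\leq C\,\mathrm{dist}(y,y')^\alpha .
$$
This H\"older bound is uniform over all configurations. In particular it holds for each $H_k$.

\emph{Step 2: smoothing.} Put $\overline P_ku(y)=\mathbb E\,u(\Psi_k(y))$, so that $\overline P_{k-1}=\overline P_kP_k$. By Lemma 4(c) and a passage to the uniform limit, $\|\overline P_ku\|_*\leq C\|u\|_*$. We claim that for Borel functions $u$ with $|u|\leq1$,
$$
\|\overline P_ku\|_*\leq Ca_k^{-2N}.
\eqno(10)
$$
Start with $u_0=u$ and use Lemma 4(d) to write $P_{k+i}u_{i-1}=u_i'+u_i$, where $|u_i|\leq\varepsilon^i$ and
$$
\|u_i'\|_*\leq C\varepsilon^{i-1}a_{k+i}^{-2N}\leq C2^{-i}a_k^{-2N}.
$$
Then $\overline P_ku=\sum_{i\geq1}\overline P_{k+i}u_i'$, which gives (10).

\emph{Step 3: removing the randomness.} We fix $\psi_1,\psi_2,\ldots$ one after another. Once $\psi_1,\ldots,\psi_k$ are fixed, define for smooth $F$ and bounded $g$
$$
X_k(F,g)=\int F\cdot\overline P_k(g\circ H_k)=\int g\,v_k,\qquad v_k=\mathbb E\big[F\circ(H_k\circ\Psi_k)^{-1}\big].
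\eqno(11)
$$
The two integrals agree because all the maps preserve volume. We have $|X_k(F,g)|\leq\|F\|_1\|g\|_\infty$. By Step 1, $\|v_k\|_{C^{1/2}}\leq C\|F\|_{C^1}$.

Suppose that $\psi_1,\ldots,\psi_{k-1}$ are fixed. Write $a=a_k$ and $\partial X=X_k-X_{k-1}$. We shall choose $\psi_k$ so that
$$
|\partial X(\widetilde F,g)|\leq c_1(\nu)\,T^{1/8}a^{d/2}
\eqno(12)
$$
whenever $T=2^t\geq2$, $r=Ta\leq1$, $Z\in\mathcal D_r$, $\widetilde F\in\mathcal F(Z,T)$, and $g\in\mathcal V_\nu$ with $\|g\|_\infty\leq1$. The constant $c_1(\nu)$ will not depend on $k$.

First we reduce (12) to finitely many inequalities. Fix $T$ and $Z$. Let $E$ be the image under $H_{k-1}$ of the $(r+2C_0a)$-neighborhood of $Z$. For $\widetilde F\in\mathcal F(Z,T)$, the functions $v_{k-1}$ and $v_k$ vanish outside $E$, whatever $\psi_k$ may be. The diameter of $E$ is at most $s=\min(1,Cr^{1/2})$.

Apply the definition of thinness to $\mathcal V_\nu$ with this $E$ and with $\delta=a^{2d+3}$. The ratio of logarithms in (7) is at most $C\log T$. Indeed, if $T\leq a^{-1/2}$, then $s\leq Ca^{1/4}$ and the ratio is bounded; otherwise $\log(1/a)\leq2\log T$. So we obtain $p_\nu$ functions $u_i$, where $p_\nu\leq c_2(\nu)T^{1/16}$.

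For each $\nu\leq T$ with $p_\nu\leq T$, \emph{select} all the pairs $(\widetilde F,u_i)$ with $\widetilde F$ in the net of Lemma 3(ii). This gives at most $CT^C$ pairs for each $Z$. Suppose that $\psi_k$ has been chosen so that
$$
|\partial X(\widetilde F,u)|\leq Ct\,a^{d/2}\qquad\text{for all selected pairs }(\widetilde F,u).
\eqno(13)
$$
Let us deduce (12). If $\nu>T$ or $p_\nu>T$, then $T$ is bounded in terms of $\nu$, and it suffices to use $\|\widetilde F\|_1\leq Cr^{d/2}=CT^{d/2}a^{d/2}$. Otherwise, replace $\widetilde F$ by the nearest element of the net. This changes $\partial X$ by at most $Cr^{d/2}T^{-d/2}=Ca^{d/2}$. Next replace $g$ by $\sum b_iu_i$. Since $2^l=R/r\leq T/a\leq a^{-2}$, Lemma 3(i) gives $\|\widetilde F\|_{C^1}\leq Ca^{-d-3}$. By (8) and (11), this replacement changes $\partial X$ by at most $c_3(\nu)a^d$. What remains is at most $Cp_\nu t\,a^{d/2}$ by (13). Thus (12) follows.

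It remains to achieve (13). For $Q\in\mathcal D_a$, let $\Pi_Q$ be the part of the $k$th Poisson configuration that lies in $Q$. These random elements are independent. For a selected pair put
$$
U=\overline P_k(u\circ H_{k-1}\circ\psi_k).
$$
Then $|U|\leq1$ and $\partial X(\widetilde F,u)=\int\widetilde F\,(U-\mathbb EU)$. The value $U(y)$ depends on $\Pi_Q$ only if $y$ lies in the $3C_0a$-neighborhood $Q^*$ of $Q$.

Divide $\mathcal D_a$ into at most $C$ classes so that the sets $Q^*$ within each class are disjoint. We fix the $\Pi_Q$ class by class. Let $U_\sigma$ be the expectation of $U$ when the first $\sigma$ classes are held fixed. Once the first $\sigma-1$ classes have been chosen,
$$
\int\widetilde F\,(U_\sigma-U_{\sigma-1})=\sum_{Q\text{ in class }\sigma}\eta_Q,\qquad
\eta_Q=\int_{Q^*}\widetilde F\,(U_\sigma-U_{\sigma-1}).
$$
Here $\eta_Q$ is a function of $\Pi_Q$ alone and has mean zero. Moreover,
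$$
\sum_Q\sup|\eta_Q|^2\leq Ca^d\sum_Q\int_{Q^*}|\widetilde F|^2\leq Ca^d .
$$
The cells $Q$ that contribute lie in at most $C$ cells of $\mathcal D_r$, all within distance $Cr$ of $Z$. Split the sum according to these cells, separate real and imaginary parts, and divide by $Ca^{d/2}$.

Let $\mathcal E_i$ group the cells $Q$ of our class by the dyadic cell of side $\min(1,2^{2^i}a)$ that contains them. Attach each of the sums just obtained to its block in $\mathcal E_i$, where $i\geq1$ is least with $2^i\geq t$. A block of $\mathcal E_i$ receives at most
$$
\sum_{t\leq2^i}2^{d2^i}\cdot C2^{Ct}\leq\exp(C2^i)
$$
sums. Lemma 1 gives values of the $\Pi_Q$ in our class for which all these sums are at most $C2^i\leq2Ct$ in modulus. Adding over the classes, we obtain (13).

\emph{Step 4: summation.} Let $H=\lim H_k$ for the maps thus chosen. Both $(H_k\circ\Psi_k)^{-1}$ and $H^{-1}$ are within $Ca_k$ of $H_k^{-1}$. Hence, by (11), $X_k(F,g)\to\int F\cdot(g\circ H)$.

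Fix $n,j,x$ and $g\in\mathcal V_\nu$ with $\|g\|_\infty\leq1$. Put $b=R^{1/(4d)}2^{-l}\leq2^{-l/2}$. If $b>a_0$, then $l$ is bounded and (9) is trivial. Otherwise take $k_1\geq0$ with $a_{k_1+1}<b\leq a_{k_1}$. By (10) and Lemma 3(iii),
$$
|X_{k_1}(F,g)|\leq C/R .
$$
For $k>k_1$, put $s_k=2^la_k<R^{1/(4d)}$. Then $T=r/a_k=R/s_k>R^{1/2}$ is a power of $2$, so (12) applies and gives
$$
|X_k(F,g)-X_{k-1}(F,g)|\leq c_1(\nu)R^{-1/2}s_k^{d/2}(R/s_k)^{1/8}=c_1(\nu)R^{-3/8}s_k^{d/2-1/8}.
$$
The $s_k$ decrease geometrically, so the sum over $k>k_1$ is at most $Cc_1(\nu)R^{-1/4}$. This proves the Proposition.

\medskip
\emph{Proof of Theorem 1. Step 1: functions of rank $\nu$.} Put $\ell_0=1$ and $\ell_n=2^{-2^n}$ for $n\geq1$. The ratios $B_n=\ell_{n-1}/\ell_n$ are even integers, at least $4$. Almost every $t\in[0,1]$ has a unique expansion
$$
t=\sum_{n\geq1}\xi_n\ell_n,\qquad\xi_n\in\{0,\ldots,B_n-1\},
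$$
and the digits $\xi_n$ are independent and uniformly distributed. We distinguish four \emph{types} of digit: $0$, $B_n-1$, other even, and other odd. The first two types are called \emph{extreme}. The type of a digit determines its parity.

Let $\mathcal P_\nu$ be the space of bounded functions on $M$ which, in each cube, coincide almost everywhere with a Borel function of the first $\nu$ digits and of the types of all the digits of $y_1,\ldots,y_d$. These are our functions of rank $\nu$. Clearly $\mathcal P_{\nu-1}\subset\mathcal P_\nu$.

Let us check that $\mathcal P_\nu$ is thin. Given $E$, $s$ and $\delta$, let $m$ be the largest index with $\ell_m\geq s$, and let $n$ be the least index with $\ell_n\leq\delta^2$. Then $n\geq m$ and
$$
2^{n-m}\leq C\,\frac{\log(2/\delta)}{\log(2/s)} .
$$
For $g\in\mathcal P_\nu$ with $\|g\|_\infty\leq1$, let $\overline g$ be obtained by averaging $g$, with respect to $dy$, over each cell of side $\ell_n$. By the independence of the digits, in each cube $\overline g$ depends only on the first $\min(\nu,n)$ digits and on the types of the first $n$ digits.

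The set $E$ meets at most $C$ cells of side $\ell_m$. On their union, $\overline g$ is therefore constant on each of at most $C\ell_\nu^{-d}4^{d(n-m)}$ sets, which do not depend on $g$. Take their indicators as the $u_i$. Then (7) holds. The product of $v$ and the volume density oscillates by at most $C\ell_n^{1/2}\|v\|_{C^{1/2}}$ on each cell of side $\ell_n$, and this gives (8).

We now fix $H$ and $c(\nu)$ given by the Proposition for the spaces $\mathcal P_\nu$. They do not depend on $K$.

\emph{Step 2: continuous functions of finite rank.} In each interval $[i\ell_\nu,(i+1)\ell_\nu]\subset[0,1]$ form a Cantor set by keeping, at every step $n>\nu$, the first and the last subinterval of length $\ell_n$ in each interval kept so far. Let $\Phi_\nu$ be the corresponding Cantor function, which rises from $i\ell_\nu$ to $(i+1)\ell_\nu$ on that interval. If $\xi_n$ is the first non-extreme digit of $t$ with $n>\nu$, then
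$$
\Phi_\nu(t)=\sum_{j\leq\nu}\xi_j\ell_j+\ell_\nu\Big(\sum_{\nu<j<n}\frac{\xi_j}{B_j-1}\,2^{\nu-j}+2^{\nu-n}\Big).
\eqno(14)
$$
So $\Phi_\nu$ is continuous and nondecreasing, maps $(0,1)$ onto itself, and takes only countably many values outside a null set. Almost everywhere it depends only on the first $\nu$ digits and on the types.

Put
$$
w(t)=\sum_{n\geq1}3^{-n}\sin\big(\pi\Phi_n(t)/\ell_n\big).
$$
This function is continuous and $|w|\leq1/2$. By (14), it depends almost everywhere only on the types of the digits.

Every level set of $w$ is null. Indeed, $\sum1/B_n<\infty$, so almost every $t$ has no extreme digits beyond some index $n_0$. For $n\geq n_0$ the $n$th sine then equals $(-1)^{\xi_n}$. The sum of the terms with $n<n_0$ takes only countably many values outside a null set. The law of $\sum_{n\geq n_0}3^{-n}(-1)^{\xi_n}$ has no atoms.

\emph{Step 3: a shear.} The Cantor functions alone would carry the volume to an atomic measure, which no homeomorphism could repair. We use $w$ to spread out the atoms. For a continuous nondecreasing map $\varphi$ of $[0,1]$ onto itself, define in each cube
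$$
\Xi_\varphi(y)=\Big(z_1+w(y_d)\prod_{i=1}^dz_i(1-z_i),\ z_2,\ldots,z_d\Big),\qquad z_i=\varphi(y_i).
$$
The first coordinate is a strictly increasing function of $z_1$, and it fixes $0$ and $1$. It is here that we use $d\geq2$: the factor $w(y_d)$ does not involve $y_1$. Thus $\Xi_\varphi$ maps each cube onto itself. On the boundary of the cube it coincides with the map described in Section 3,\,D, so it is a continuous map of $M$. It is a homeomorphism when $\varphi$ is strictly increasing.

Let $\varphi$ be a convex combination of $\Phi_0,\ldots,\Phi_\nu$. Then $f\circ\Xi_\varphi\in\mathcal P_\nu$ for every $f\in C(M)$. Moreover, in each cube the image $\mu_\varphi$ of the volume under $\Xi_\varphi$ is a good measure. It is positive on open sets because $\Xi_\varphi$ is continuous and onto. It vanishes on the boundary because $\Xi_\varphi$ maps the interior into itself. Finally, outside a null set $z$ takes countably many values, all interior, and for each of them the point $\Xi_\varphi(y)$ determines $w(y_d)$. Since the level sets of $w$ are null, $\mu_\varphi$ has no atoms.

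\emph{Step 4: the change of variable.} Let $\omega$ be a common modulus of continuity of the functions in $K$. Choose $0<\varepsilon_\nu\leq2^{-\nu}$ so that
$$
\sum_{\nu\geq1}c(\nu)\,\omega(\varepsilon_\nu)<\infty .
\eqno(15)
$$
Put $\varphi_0=\Phi_0$. Applying E in each cube, we find a homeomorphism $\kappa_0$ of $M$ that carries $\mu_{\varphi_0}$ to the volume.

Suppose that $\varphi_{\nu-1}$ and $\kappa_{\nu-1}$ have been defined, and put
$$
\varphi_\nu=(1-\delta_\nu)\varphi_{\nu-1}+\delta_\nu\Phi_\nu,\qquad0<\delta_\nu\leq2^{-\nu}.
$$
As $\delta_\nu\to0$, the map $\Xi_{\varphi_\nu}$ tends uniformly to $\Xi_{\varphi_{\nu-1}}$, and so $\mu_{\varphi_\nu}$ tends weakly to $\mu_{\varphi_{\nu-1}}$. By Lemma 2, applied in each cube, there are arbitrarily small $\delta_\nu$ and homeomorphisms $\theta_\nu$ arbitrarily close to the identity that carry $\mu_{\varphi_\nu}$ to $\mu_{\varphi_{\nu-1}}$. Put
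$$
\kappa_\nu=\kappa_{\nu-1}\circ\theta_\nu,\qquad h_\nu=\kappa_\nu\circ\Xi_{\varphi_\nu}
$$
(and $h_0=\kappa_0\circ\Xi_{\varphi_0}$). We choose $\delta_\nu$ and $\theta_\nu$ so that $\kappa_\nu$, $\kappa_\nu^{-1}$ and $h_\nu$ are each within $\varepsilon_\nu$ of their predecessors. Every $h_\nu$ carries the volume to itself.

The maps $\kappa_\nu$ and their inverses converge uniformly, so $\kappa=\lim\kappa_\nu$ is a homeomorphism. The function $\varphi=\lim\varphi_\nu$ is a combination of all the $\Phi_\nu$ with positive coefficients. Since $\Phi_\nu(i\ell_\nu)=i\ell_\nu$, it is strictly increasing. Hence $h_\infty=\lim h_\nu=\kappa\circ\Xi_\varphi$ is a volume-preserving homeomorphism. We set
$$
h=h_\infty\circ H .
$$

Let $f\in K$ and $g_\nu=f\circ h_\nu$. Then $g_\nu\in\mathcal P_\nu$ and $\|g_\nu-g_{\nu-1}\|_\infty\leq\omega(\varepsilon_\nu)$. Also,
$$
f\circ h=g_0\circ H+\sum_{\nu\geq1}(g_\nu-g_{\nu-1})\circ H,
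$$
where the series converges uniformly. By (9) and (15),
$$
\|D_{n,j}(f\circ h)\|_\infty\leq2^{-j/4}\Big(c(0)\|f\|_\infty+\sum_{\nu\geq1}c(\nu)\,\omega(\varepsilon_\nu)\Big)\leq A2^{-j/4},
$$
with $A$ independent of $f\in K$. Now apply (3) to $G=f\circ h$. These functions are equicontinuous, so for fixed $j$ the last term in (3) tends to $0$ as $n\to\infty$, uniformly in $x$ and $f$. Letting $j\to\infty$, we obtain Theorem 1.

\medskip
\emph{Proof of Theorem 2.} We may assume that $\alpha\geq1/2$. Apply the Proposition with every $\mathcal V_\nu$ equal to the span of $f$, and take $h=H$. Then (3) holds for $G=f\circ h$. With $j=0$ it shows that the sums $S_nG$ are uniformly bounded. For fixed $j$, its last term tends to $0$ as $n\to\infty$ at each Lebesgue point of $G$, and it does so uniformly if $G$ is continuous. It remains to let $j\to\infty$.

\begin{center}
\textbf{5. Remarks and Open Problems}
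\end{center}

1. Theorem 1 fails on the circle, even if $h$ is only required to be absolutely continuous. Let $\omega$ be a concave modulus of continuity with $\omega(\delta)\log(1/\delta)\to\infty$ as $\delta\to0$. Let $K$ consist of the functions bounded by $1$ whose modulus of continuity is at most $\omega$. If $h$ is absolutely continuous, then for some $\gamma>0$ the set $E=\{|h'|>\gamma\}$ has a density point $x_0$.

The set $Z$ of zeros of the $n$th Dirichlet kernel centered at $x_0$ cuts $\mathbb T$ into arcs of length comparable to $1/n$. Put $f_n(s)=\pm\omega(\mathrm{dist}(s,h(Z)))$, with the sign of the kernel at $h^{-1}(s)$. The functions $f_n$ lie in a fixed multiple of $K$. If $E$ fills $9/10$ of an arc, then $|f_n\circ h|\geq\omega(c/n)$ on its middle third. This happens for at least half of the arcs at distance between $r$ and $2r$ from $x_0$, whenever $C/n<r<r_0$. Hence the $n$th Fourier sum of $f_n\circ h$ at $x_0$ is at least $c\,\omega(c/n)\log n$ for large $n$. By the Banach--Steinhaus theorem, the Fourier series of $f\circ h$ diverges at $x_0$ for some $f\in K$.

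\medskip
2. The H\"older property in Theorem 2 cannot be added to Theorem 1. Take $g\in C(\mathbb T^d)$ whose expansion does not converge uniformly, and let $\omega_g$ be its modulus of continuity. Let $K$ consist of the functions bounded by $1$ whose modulus of continuity is at most $\omega_g(1/\log(e/\delta))$, $0<\delta\leq1$. If $h^{-1}$ is H\"older, then a nonzero multiple of $f=g\circ h^{-1}$ belongs to $K$, while $f\circ h=g$.

\medskip
3. We do not know whether $h$ in Theorem 2 can be bi-Lipschitz. We also leave open whether Theorem 1 holds for unrestricted rectangular sums on $\mathbb T^d$. Their kernels have several independent scales, and Lemma 3 does not apply to them.

\begin{center}
\textbf{References}
\end{center}

\begin{enumerate}
\item N. K. Bary, \emph{A treatise on trigonometric series}, Pergamon Press, Oxford, 1964.

\item J. Cheeger, M. Gromov, M. Taylor, ``Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds'', \emph{J. Differential Geom.}, 17 (1982), 15--53.

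\item A. Fathi, ``Structure of the group of homeomorphisms preserving a good measure on a compact manifold'', \emph{Ann. Sci. \'Ecole Norm. Sup.}, 13 (1980), 45--93.

\item L. H\"ormander, ``The spectral function of an elliptic operator'', \emph{Acta Math.}, 121 (1968), 193--218.

\item J.-P. Kahane, Y. Katznelson, ``S\'eries de Fourier des fonctions born\'ees'', in: \emph{Studies in Pure Mathematics}, Budapest, 1983, 395--410.

\item G. Kozma, A. Olevskii, ``Luzin's problem on Fourier convergence and homeomorphisms'', arXiv:2112.00078.

\item G. Kozma, A. Olevskii, ``Homeomorphisms and Fourier expansion'', arXiv:2306.17325.

\item V. V. Lebedev, ``Change of variable and the rapidity of decrease of Fourier coefficients'', \emph{Mat. Sbornik}, 181:8 (1990), 1099--1113; corrected translation, arXiv:1508.06673.

\item V. Lebedev, A. Olevskii, ``Homeomorphic changes of variable and Fourier multipliers'', arXiv:1803.02177.

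\item L. Lov\'asz, J. Spencer, K. Vesztergombi, ``Discrepancy of set-systems and matrices'', \emph{European J. Combin.}, 7 (1986), 151--160.

\item J. R. Munkres, \emph{Elementary differential topology}, Princeton Univ. Press, 1966.

\item J. C. Oxtoby, S. M. Ulam, ``Measure-preserving homeomorphisms and metrical transitivity'', \emph{Ann. of Math.}, 42 (1941), 874--920.

\item M. A. Pinsky, N. K. Stanton, P. E. Trapa, ``Fourier series of radial functions in several variables'', \emph{J. Funct. Anal.}, 116 (1993), 111--132.

\item A. A. Sahakian, ``On Bohr's theorem for multiple Fourier series'', \emph{Math. Notes}, 64:6 (1998), 787--797.

\item A. A. Sahakian, ``Convergence of double Fourier series after a change of variable'', \emph{Math. Notes}, 74:2 (2003), 255--265.

\item B. Xu, ``Derivatives of the spectral function and Sobolev norms of eigenfunctions on a closed Riemannian manifold'', \emph{Ann. Global Anal. Geom.}, 26 (2004), 231--252.
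\end{enumerate}

\end{document}
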